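\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\fix}{\operatorname{fix}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Uniformity of word maps]{Closed curves on random dessins\\ and uniformity of word maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A word $w$ in a free group is evaluated at independent uniform permutations of degree $n$. The result is shown to be asymptotically uniform in total variation, up to the parity constraint, if and only if $w$ is neither trivial nor a proper power. The distance to the uniform law is found asymptotically, and a local limit theorem is proved. In particular, the long cycles obey the Poisson--Dirichlet law, and every even permutation with a sufficiently long cycle is a value of $w$. The proof rests on a cut-and-join recursion that is valid in any compact group. For Haar unitary matrices the same recursion shows that the eigenvalues of $w$ have sine kernel statistics.
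\end{abstract}

\maketitle

\section{Introduction and preliminaries}

Let $w$ be an element of the free group $F_r$, and let $\sigma=(\sigma_1,\dots,\sigma_r)$ be independent uniform elements of $S_n$. We call $w$ a {\em non-power} if it is not of the form $u^d$ with $d\ge2$; in particular, $w\ne1$. The study of the random permutation $w(\sigma)$ starts from a theorem of Nica:

\begin{thm}{\rm (Nica, \cite{N})}
If $w$ is a non-power and $l$ is fixed, then the number of $l$-cycles of $w(\sigma)$ converges in law, as $n\to\infty$, to a Poisson variable with mean $1/l$.
\end{thm}

For $r=2$ this is a statement about Grothendieck's dessins. A transitive pair $(\sigma_1,\sigma_2)$ is a dessin with $n$ labeled edges, that is, a connected cover of $\mathbb{C}P^1\setminus\{0,1,\infty\}$, and $w$ is a closed curve in the base. The cycle type of $w(\sigma)$ lists the degrees of the lifts of this curve. When the curve is a loop around $\infty$, we get the ramification profile by which dessins are enumerated in Zograf's paper \cite{Z}.

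A uniform permutation has the same limit laws for short cycles. We ask whether $w(\sigma)$ is close to uniform {\em as a whole}, that is, in total variation. Words with this property are called almost uniform. On finite simple groups almost uniformity was proved for the commutator by Garion and Shalev \cite{GS}, for further special words by Larsen and Shalev \cite{LS2}, and for products of two non-trivial words in disjoint sets of letters by Larsen, Shalev and Tiep \cite{LST}. For an arbitrary word, the results known to us concern characters $\chi^\lambda$ with few boxes outside the first row of $\lambda$ (Puder and Parzanchevski \cite{PP}, Hanany and Puder \cite{HP}, Cassidy \cite{C}). These characters depend only on the short cycles. To the best of our knowledge, even the limit law of the longest cycle has remained open for a general non-power.

\begin{defn}{\rm (\cite{PP})}
Let $w$ be a non-power that is not {\em primitive} (not a member of a basis of $F_r$). Its {\em primitivity rank} $\pi(w)$ is the least rank of a subgroup containing $w$ as a non-primitive element. The number of such subgroups of rank $\pi(w)$ is denoted by $c(w)$.
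\end{defn}

One has $2\le\pi(w)\le r$ and $1\le c(w)<\infty$. Primitive words give exactly the uniform law. In this paper we prove that for all other non-powers the total variation distance from $w(\sigma)$ to the uniform law on $S_n$, or on $A_n$ if all exponent sums of $w$ are even, equals
\[
\frac{c(w)}{e}\,n^{1-\pi(w)}+O\big(n^{-\pi(w)}\big).
\]
The full statement, which includes a local limit theorem, is Theorem \ref{sym}; its unitary counterpart is Theorem \ref{unit}. The following result is needed only to identify the sharp rate.

\begin{thm}\label{HP}{\rm (\cite{PP} for $j=1$, \cite{HP} for $j\ge2$)}
Let $w$ be a non-primitive non-power, and let $\nu$ be a fixed partition of $j$. Then $\E\,\chi^{(n-j,\nu)}(w(\sigma))$ equals $c(w)n^{1-\pi(w)}+O(n^{-\pi(w)})$ for $j=1$, and is $O(n^{-\pi(w)})$ for $j\ge2$.
\end{thm}

Our method resembles that of \cite{Z}, where deleting an edge of a dessin either joins two cycles or cuts one, and this gives a recursion. We perform our surgery on a graph attached to the word. Removing a bundle of parallel edges from this graph gives a ``join'' term, which is small, and ``cut'' terms, which belong to a simpler word. The action of $\widehat{\mathfrak{gl}(\infty)}$, responsible in \cite{Z} for the KP hierarchy, is related to the rule, used in Section 3, that a power sum moves a single fermion. The graph we use is Whitehead's \cite{W}, and our cut is the inverse of a Stallings fold \cite{St}. The gain in the join term comes from the multiplicity principle familiar from quasirandom groups \cite{G}.

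\begin{defn}
A system of cyclically reduced non-powers $w_1,\dots,w_s$ is {\em separated} if $w_i$ is not conjugate to $w_j^{\pm1}$ for $i\neq j$.
\end{defn}

Given such a system, let $L$ be its total length and $r$ the number of letters that occur in it. We read the words cyclically and call the $L$ places between consecutive symbols {\em corners}. The {\em Whitehead graph} has two vertices $a^+,a^-$ for each letter $a$, and one edge for each corner. The corner that precedes an occurrence of $a$, or follows an occurrence of $a^{-1}$, is attached to $a^+$. The corner on the other side of the same occurrence is attached to $a^-$. Thus the edges at either of $a^\pm$ correspond to the occurrences of $a^{\pm1}$. There are no loops, because the words are cyclically reduced.

\begin{lemma}\label{nb}
If the system is separated and $L>r$, then some vertex of the Whitehead graph has two distinct neighbors.
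\end{lemma}

\begin{proof}
Suppose not. Then in the $2s$ cyclic words $w_i^{\pm1}$ each symbol determines the next one. Since $L>r$, some symbol occurs at two different places in these words, and the infinite periodic sequences read from the two places coincide. If both places lie in the same cyclic word, that word is a proper power. Otherwise two of the $2s$ cyclic words are powers of the same cyclic word, and so are equal. This is impossible, because the system is separated and no non-trivial element of a free group is conjugate to its inverse.
\end{proof}

Consider now any finite graph without loops. Let each edge carry a finite set of indices, and let each vertex $u$ carry a tensor $T_u$ with one index for each edge at $u$. The {\em contraction} is the sum over all indices of the product of the entries. We write $\|T_u\|$ for the Euclidean norm.

\begin{lemma}\label{contr}
The contraction is at most $\prod_u\|T_u\|$ in absolute value. If $B$ is the set of all edges between two adjacent vertices $u$ and $v$, then the factor $\|T_u\|$ may be replaced by the operator norm of $T_u$, regarded as a matrix whose rows are given by the indices on $B$.
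\end{lemma}

\begin{proof}
Delete $B$, join $u$ and $v$ into one vertex, and put the matrix product $T_u^{\,t}\,T_v$ there. The contraction does not change and no loop appears. The new tensor has norm at most $\|T_u\|_{\rm op}\|T_v\|\le\|T_u\|\|T_v\|$. Repeat until no edges are left.
\end{proof}

\section{Counting problem}

Let $G$ be a compact group with Haar probability measure, and let $w_1,\dots,w_s$ be a separated system. Choose irreducible unitary representations $V_1,\dots,V_s$ with characters $\chi_1,\dots,\chi_s$. When $G=S_n$, the mean of $\prod_i\chi_i(w_i)$ is a Fourier coefficient of the count of covers by the degrees of the lifts of $w_1,\dots,w_s$.

To obtain a closed recursion we also give every letter $a$ a {\em weight}
\[
f_a(g)=\eta_a^*\,\rho_a(g)\,\xi_a,
\]
where $\rho_a$ is a finite-dimensional unitary representation and $\xi_a,\eta_a$ are unit vectors. Put
\begin{equation}\label{Om}
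\Omega=\int_{G^r}\prod_{i=1}^s\chi_i(w_i(g))\prod_a f_a(g_a)\,dg,
\end{equation}
\[
D=\max_i\dim V_i,\qquad m=\max_i\int_G|\chi_i|^{2L},\qquad S=\prod_a\dim\rho_a .
\]
Note that $m\ge1$. All our results follow from the next estimate.

\begin{thm}\label{main}
With $k=L-r$, we have
\begin{equation}\label{ind}
|\Omega|\le(k+1)\,m^{k+1}\,S^2\,D^{-15^{-k}}.
\end{equation}
In particular, $|\Omega|\le L\,m^LS^2D^{-\eps}$, where $\eps=15^{-L}$.
\end{thm}

\begin{proof}
We begin by writing $\Omega$ as a short sum of contractions. To an occurrence of $a$ in $w_i$ assign the representation $V_i$, and to an occurrence of $a^{-1}$ its complex conjugate. Let $W_a$ be the tensor product of these representations over all $L_a$ occurrences of $a^{\pm1}$.

Expand the traces in (\ref{Om}) in orthonormal bases, with one index at each corner. Since the inverse of a unitary matrix is its conjugate transpose, $\Omega$ is the sum over all indices of the product of the entries of the matrices
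\[
A_a=\int_G f_a(g)\,W_a(g)\,dg .
\]
The row of $A_a$ is read on the edges at $a^+$, and the column on the edges at $a^-$.

The integral of $\rho_a\otimes W_a$ is the orthogonal projection onto the invariant vectors. Letting $\psi$ run over an orthonormal basis of these, we get
\begin{equation}\label{A}
A_a=\sum_\psi\psi_\eta\,\psi_\xi^*,\qquad
\psi_\eta=(\eta_a^*\otimes1)\psi,\quad \psi_\xi=(\xi_a^*\otimes1)\psi .
\end{equation}
By H\"older's inequality, the number of terms is at most $\dim\rho_a\cdot m^{L_a/(2L)}$. Hence $\Omega$ is a sum of at most $mS$ contractions over the Whitehead graph, with tensors $\psi_\eta$ at $a^+$ and $\overline{\psi_\xi}$ at $a^-$. All these tensors have norm at most $1$, so $|\Omega|\le mS$ by Lemma \ref{contr}.

We now use induction on $k$. If $k=0$, every letter occurs once. Take a letter $a$ in a word $w_i$ with $\dim V_i=D$. Then $W_a$ is irreducible of dimension $D$, and $A_a=0$ unless $\dim\rho_a\ge D$. So either $\Omega=0$, or $S\ge D$ and $|\Omega|\le mS\le mS^2/D$. This is (\ref{ind}) for $k=0$.

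Let $k>0$. By Lemma \ref{nb}, some vertex has two distinct neighbors. Replacing a letter by its inverse if necessary, which turns its weight into a matrix coefficient of the conjugate representation, we may assume that this vertex is $a^+$. Let $v$ be one of its neighbors, and let $B$ be the bundle of all edges between $a^+$ and $v$. We identify $B$ with a non-empty proper subset of the occurrences of $a^{\pm1}$, so that $W_a=W_B\otimes W_{B^c}$.

For an irreducible representation $\kappa$ of dimension $d_\kappa$, the projection onto the $\kappa$-isotypic part of the first factor is
\[
\Pi_\kappa=d_\kappa\int_G\overline{\chi_\kappa(h)}\;W_B(h)\otimes1\;dh .
\]
Put $T=D^{2\cdot15^{-k}}$, and let $\Pi$ be the sum of the $\Pi_\kappa$ over those $\kappa$ that occur in $W_B$ and have $d_\kappa\le T$. The number of such $\kappa$ is at most $\int|\chi_{W_B}|^2\le m$. Substituting
\[
A_a=(1-\Pi)A_a+\sum_\kappa\Pi_\kappa A_a
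\]
into $\Omega$ produces terms of two kinds.

\begin{enumerate}[(i)]
\item {\em The bundle joins its endpoints.} In the term with $(1-\Pi)A_a$, the tensor at $a^+$ becomes $(\eta_a^*\otimes1)\psi'$, where $\psi'=(1-\Pi)\psi$. The vector $\psi'$ is invariant and has norm at most $1$. Regard it as a matrix $\Psi$ with rows indexed by a basis of $W_B$. Then $\Psi\Psi^*$ commutes with the action of $G$ on $W_B$ and has trace at most $1$. Its range contains only irreducible representations of dimension greater than $T$. Each non-zero eigenvalue therefore has multiplicity greater than $T$, and $\|\Psi\|_{\rm op}\le T^{-1/2}$. Contraction with $\eta_a$ does not increase the operator norm. By Lemma \ref{contr}, the whole term is at most $mS\,T^{-1/2}$ in absolute value.

\item {\em The bundle is cut off.} The change of variable $g'=hg$ gives
\[
\Pi_\kappa A_a=d_\kappa\sum_{p,q=1}^{d_\kappa}\iint
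\overline{\kappa(g')_{pq}}\;\kappa(g)_{pq}\,f_a(g)\;W_B(g')\otimes W_{B^c}(g)\,dg'\,dg .
\]
Each of the $d_\kappa^2$ integrals leads to an expression $\Omega'$ of the form (\ref{Om}), for the system in which the occurrences from $B$ are replaced by a new letter $a'$. The weights of $a'$ and $a$ are matrix coefficients of $\overline\kappa$ and $\kappa\otimes\rho_a$, taken at unit vectors. The substitution $a'\mapsto a$ takes the new words to the old ones symbol by symbol, so the new system is again separated. It has the same $L$, $D$ and $m$, while $k$ drops by $1$ and $S$ is multiplied by $d_\kappa^2\le T^2$.
\end{enumerate}

Adding the two kinds of terms and applying the induction hypothesis, we obtain
\[
|\Omega|\le mS\,T^{-1/2}+mT^3\cdot k\,m^k\,(ST^2)^2\,D^{-15^{-(k-1)}} .
\]
By the choice of $T$, both $T^{-1/2}$ and $T^7D^{-15^{-(k-1)}}$ equal $D^{-15^{-k}}$. This proves (\ref{ind}).
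\end{proof}

\section{Applications}

Theorem \ref{main} is useful when the moments of a character are much smaller than its degree. We first show that this holds for all characters of $S_n$ that are visible on a typical permutation.

Fix a separated system of total length $L$. Throughout, $n$ is large, and implied constants depend on the words. Put
\[
\eps=15^{-L},\qquad \beta=\frac{\eps}{100L^2},\qquad \delta=\frac{\beta}{4L},\qquad
J=\lfloor n^\beta\rfloor,\qquad p=\lfloor n^\delta\rfloor .
\]
The {\em level} of a partition $\lambda$ of $n$ is $n-\max(\lambda_1,\lambda_1')$. At most $2^{j+1}$ partitions have level $\le j$. Let $\Lambda$ be the set of partitions of $n$ with at most $p$ diagonal boxes. Such a partition is determined by its first $p$ rows and columns, so $|\Lambda|\le(n+1)^{2p}$. We write $\cyc(g)$ and $\fix(g)$ for the numbers of cycles and of fixed points of $g$, and use three standard facts.

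\begin{enumerate}[(a)]
\item If $\cyc(g)\le p$ and $\lambda\notin\Lambda$, then $\chi^\lambda(g)=0$. If $\lambda\in\Lambda$, then $|\chi^\lambda(g)|\le(2p)^{\cyc(g)}$ for every $g$. Both claims follow from the Murnaghan--Nakayama rule. A rim hook contains at most one diagonal box. Removing a rim hook of a given length moves one fermion down by a given distance, and the move must either start at one of at most $p$ particles above the Fermi level or end at one of at most $p$ holes below it.

\item If $\nu$ is a partition of $j$ and $g$ has cycle lengths $l_1,\dots,l_k$, then
\[
\chi^{(n-j,\nu)}(g)=\Big\langle s_\nu,\ \prod_{i=1}^k(1+{\rm p}_{l_i})\sum_{t\ge0}(-1)^t{\rm e}_t\Big\rangle,
\]
where ${\rm p}_l$ and ${\rm e}_t$ are the power sums and the elementary symmetric functions \cite[Ch.~I, \S7]{M}. At most $(k+1)^j$ terms have degree $j$, and each contributes at most $\chi^\nu(1)\le j^j$. Hence $|\chi^\lambda(g)|\le((k+1)j)^j$ for $\lambda$ of level $j\ge1$.

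\item Inserting the points one at a time shows that, for a positive integer $x$, the mean of $x^{\cyc(g)}$ over $S_n$ is $\binom{n+x-1}{n}\le(n+1)^{x-1}$. In particular, a uniform element of a coset of $A_n$ has more than $p$ cycles with probability at most $2(n+1)2^{-p}$.
\end{enumerate}

\begin{lemma}\label{coef}
Let $\sigma_1,\dots,\sigma_r$ be independent and uniform in prescribed cosets of $A_n$ in $S_n$. Let $\lambda^1,\dots,\lambda^s\in\Lambda$, and let $j$ be the largest of their levels. Then
\[
\Big|\E\prod_{i=1}^s\chi^{\lambda^i}(w_i(\sigma))\Big|\le
\begin{cases} n^{-\eps j/4}, & 1\le j\le J,\\ e^{-\eps J/2}, & j>J.\end{cases}
\]
\end{lemma}

\begin{proof}
The uniform law on a coset has density $1\pm\sgn$. So the mean is a signed sum of $2^r$ integrals (\ref{Om}) with $S=1$, and is at most $2^rL\,m^LD^{-\eps}$ in absolute value. Transposing a partition changes neither $m$ nor $D$, so in estimating them we may assume $\lambda_1\ge\lambda_1'$.

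If $\lambda_1=n-j\ge j$, then $\chi^\lambda(1)\ge\binom{n-j}{j}$. Indeed, put $1,\dots,j$ in the first row of a standard tableau, and choose freely which $j$ of the other numbers go to the lower rows.

Let $1\le j\le J$. Then $D\ge n^{j/3}$. A representation of level $i\le j$ is contained in $(\mathbb C^n)^{\otimes i}$. Hence $m$ is at most the number of set partitions of a set of size $2Lj$, and $m\le(2Lj)^{2Lj}$. It follows that $m^L\le n^{\eps j/40}$, which gives the first bound.

Let $j>J$. A diagram of level $j$ has $\lambda_1\ge\sqrt n\ge2J$. It therefore contains a diagram with $2J$ boxes in the first row and $J$ boxes below it, and $D\ge\binom{2J}{J}\ge2^J$. By (a) and (c), $m\le(n+1)^x$ with $x=(2p)^{2L}=O(n^{\beta/2})$. Thus $m^L=e^{o(J)}$, which gives the second bound.
\end{proof}

We can now prove the main result. Let $G_n$ be either $S_n$ or $A_n$. Put $H_n=S_n$ if $G_n=S_n$ and some exponent sum of $w$ is odd, and $H_n=A_n$ otherwise.

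\begin{thm}\label{sym}
Let $w$ be a non-primitive non-power, and let $\sigma_1,\dots,\sigma_r$ be independent and uniform in $G_n$. Then the total variation distance between the law of $w(\sigma)$ and the uniform law on $H_n$ is
\begin{equation}\label{tv}
\frac{c(w)}{e}\,n^{1-\pi(w)}+O\big(n^{-\pi(w)}\big).
\end{equation}
Moreover, there is $\delta=\delta(w)>0$ such that, uniformly over $g\in H_n$ with $\cyc(g)\le n^\delta$,
\begin{equation}\label{loc}
\Prob(w(\sigma)=g)=\frac1{|H_n|}\Big(1+O\big(\cyc(g)\,n^{1-\pi(w)}\big)\Big).
\end{equation}
\end{thm}

\begin{proof}
The law of $w(\sigma)$ is invariant under conjugation by $S_n$, so we may assume that $w$ is cyclically reduced. Write $\pi=\pi(w)$, and note that $\pi\le L$. We first prescribe the signs of the $\sigma_i$. Then $w(\sigma)$ lies in a fixed coset of $A_n$. Let $U$ be the uniform law on this coset, and put $b_\lambda=\E\,\chi^\lambda(w(\sigma))$.

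For $g$ in the coset, $\lambda$ and its transpose contribute equally to the inversion formula $n!\,\Prob(w(\sigma)=g)=\sum_\lambda b_\lambda\chi^\lambda(g)$. If $\cyc(g)\le p$, then (a) gives
\begin{equation}\label{dens}
\frac{\Prob(w(\sigma)=g)}{U(g)}=1+b\,(\fix(g)-1)+R(g),\qquad
R=\frac12\sum_\lambda b_\lambda\chi^\lambda ,
\end{equation}
where $b=b_{(n-1,1)}$ and the sum is over $\lambda\in\Lambda$ of level at least $2$.

Put $j_0=\lceil5\pi/\eps\rceil$, so that $\delta j_0<1$. For $\lambda_1\ge n-j_0$, the function $\chi^\lambda(w(\sigma))$ is a polynomial of degree at most $Lj_0$ in the entries of the permutation matrices $\sigma_i$. Since $A_n$ is $(n-2)$-transitive, its mean does not depend on the prescribed signs. By Theorem \ref{HP},
\[
b=c(w)\,n^{1-\pi}+O(n^{-\pi}),
\]
and $b_\lambda=O(n^{-\pi})$ for levels $2,\dots,j_0$. Lemma \ref{coef} bounds all the remaining coefficients. Together they give $\sum b_\lambda^2=O(n^{-2\pi})$ for the sum defining $R$, and by orthogonality
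\begin{equation}\label{R}
\int|R|\,dU=O(n^{-\pi}).
\end{equation}

We also need a pointwise bound. Let $k=\cyc(g)\le p$. By (b), the levels $2,\dots,j_0$ contribute $O(k^{j_0}n^{-\pi})=O(k\,n^{1-\pi})$ to $R(g)$. A level $j$ with $j_0<j\le J$ contributes at most
\[
2^{j+1}\,n^{-\eps j/4}\,((k+1)j)^j\le n^{-\eps j/5},
\]
and the sum of these bounds is $O(n^{-\pi})$. By (a), the levels above $J$ contribute at most $|\Lambda|\,(2p)^p\,e^{-\eps J/2}\le e^{-\eps J/3}$. Hence $R(g)=O(k\,n^{1-\pi})$.

To remove the condition on the signs when $G_n=S_n$, average over them. If some exponent sum is odd, exactly half of the choices lead to each coset. So (\ref{dens}) and both bounds on $R$ remain true with $U$ uniform on $H_n$. This proves (\ref{loc}).

Finally, the total variation distance is the sum of the positive parts of $U(g)-\Prob(w(\sigma)=g)$. By (c), the elements with more than $p$ cycles contribute $O(n^{-\pi})$. Since $b>0$, it follows from (\ref{dens}) and (\ref{R}) that the distance is $b\cdot U(\fix=0)+O(n^{-\pi})$. As $U(\fix=0)=1/e+O(1/n)$, we get (\ref{tv}).
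\end{proof}

\begin{cor}
A word is almost uniform on the alternating groups if and only if it is a non-power. For a non-power $w$, the ordered cycle lengths of $w(\sigma)$, divided by $n$, converge to the Poisson--Dirichlet law with parameter $1$. If $H_n$ contains $n$-cycles, then $w(\sigma)$ is an $n$-cycle with probability $[S_n:H_n]/n+O(n^{-2})$.
\end{cor}

\begin{proof}
For a non-power, Theorem \ref{sym} transfers these statements from the uniform law on $H_n$; see \cite{Ga} for the Poisson--Dirichlet law on $A_n$. If $w=u^d$ with $u$ a non-power and $d\ge2$, then $w(\sigma)$ is close in total variation to the $d$-th power of a uniform permutation. The probability that it has no fixed point therefore tends to $\exp(-\sum_{l|d}1/l)\neq1/e$. The trivial word is clearly not almost uniform.
\end{proof}

Different curves lift almost independently:

\begin{cor}
Let $w_1,\dots,w_s$ be separated, and let the $\sigma_i$ be independent and uniform in prescribed cosets of $A_n$. Then the cycle types of $w_1(\sigma),\dots,w_s(\sigma)$ are jointly within $O(n^{-\eps/4})$, in total variation, of the cycle types of independent uniform permutations of the same parities.
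\end{cor}

\begin{proof}
Conjugate the $w_i(\sigma)$ by independent uniform elements of $S_n$. On tuples whose members have at most $p$ cycles, the resulting law has density $1+R$ with respect to the uniform law on the product of cosets. Here $R$ is $2^{-s}$ times the part of the Fourier series indexed by the tuples in $\Lambda^s$ of positive largest level. By Lemma \ref{coef}, the sum of the squares of its coefficients is $O(n^{-\eps/2})$. Hence the mean of $|R|$ is $O(n^{-\eps/4})$, and we conclude as in Theorem \ref{sym}.
\end{proof}

Next we consider the image of a word map. For every $w\ne1$, Larsen and Shalev \cite{LS1} showed that it contains a proportion $n^{-O(1)}$ of $A_n$, and Schneider and Thom \cite{ST} showed that it is asymptotically dense in the Hamming metric. Shalev conjectured that a non-power is surjective on $A_n$ for large $n$ (see \cite{ST}). We confirm this for all elements except those of bounded order.

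\begin{cor}\label{image}
For every non-power $w$ there is a constant $C$ such that, for all $n$, every element of $A_n$ with a cycle of length at least $C$ is a value of $w$ on $A_n$.
\end{cor}

\begin{proof}
Primitive words are surjective, so assume that $w$ is not primitive. By (\ref{loc}), for each $k$ there is $N(k)$ such that every even permutation with at most $k$ cycles on at least $N(k)$ points is a value of $w$ on the alternating group. Values on disjoint sets of points can be placed side by side.

Set aside a longest cycle of the given permutation. The other cycles of length at least $N(2)$ can be realized singly if their length is odd, and in pairs if it is even. At most one of them is left over. For each $l<N(2)$, the free group has a finite quotient in which $w$ has order exactly $l$ \cite{S}. On two copies of the regular action of this quotient, the generators act by even permutations and all cycles of $w$ have length $l$. So the $l$-cycles can be realized in batches of a fixed size.

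What remains, together with the longest cycle, is an even permutation with at most $k_0=k_0(w)$ cycles. It suffices to take $C=N(k_0)$.
\end{proof}

The last application is to unitary groups. For general words the global fluctuations of the spectrum were determined in \cite{MSS}, the expansion of the moments in \cite{MP}, and bounds for Fourier coefficients and small balls in \cite{AGL}. We obtain the statistics at the scale of the eigenvalue spacing.

\begin{thm}\label{unit}
Let $w$ be a non-power, let $U_1,\dots,U_r$ be independent Haar elements of $U(n)$, and fix $k\ge1$. For large $n$, the $k$-point correlation measure of the eigenangles of $w(U_1,\dots,U_r)$ has a continuous density with respect to $\prod_i d\theta_i/2\pi$. Uniformly in $\theta$, this density equals
\[
\det\left[\frac{\sin\big(n(\theta_i-\theta_j)/2\big)}{\sin\big((\theta_i-\theta_j)/2\big)}\right]_{i,j=1}^k+O(n^{k-1}).
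\]
In particular, the rescaled eigenangles converge to the sine process.
\end{thm}

\begin{proof}
We may assume that $w$ is cyclically reduced. Irreducible characters of $U(n)$ are indexed by sets $X=\{x_1<\dots<x_n\}$ of integers. In terms of the eigenvalues $z_i$,
\[
\chi_X=\det(z_i^{x})_{x\in X}\big/\det(z_i^{x})_{x\in X_0},\qquad X_0=\{0,\dots,n-1\}.
\]
Let $\mathcal X$ be the family of sets with $1\le|X\setminus X_0|\le k$.

The Fourier coefficients of the correlation measure are the means of
\[
M_q=\sum z_{i_1}^{q_1}\cdots z_{i_k}^{q_k},\qquad q\in\mathbb Z^k,
\]
where the indices $i_1,\dots,i_k$ are distinct. Multiplying by the Vandermonde determinant, we see that $M_q$ is a sum over tuples of distinct $t_1,\dots,t_k\in X_0$. Each term is $0$ or $\pm\chi_X$, where $X$ is obtained from $X_0$ by moving every $t_i$ to $t_i+q_i$.

The terms with $X=X_0$ give the mean for a single Haar matrix, whose correlation function is the determinant in the statement. A given $X\in\mathcal X$ arises from at most $k\cdot k!\,n^{k-1}$ pairs $(t,q)$. Indeed, a chosen element of $X_0\setminus X$ must be among the $t_i$, and $t$ leaves at most $k!$ choices for $q$. It is therefore enough to prove that
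\begin{equation}\label{sum}
\sum_{X\in\mathcal X}\big|\E\,\chi_X(w)\big|=O(1).
\end{equation}

At most $2k$ of the gaps $c_i=x_{i+1}-x_i-1$ are non-zero. Let $y=y(X)$ be the largest of the numbers $c_i$ and $\min(i,n-i)$ over all $i$ with $c_i\ne0$, and put $y=0$ if there are no such $i$. Then $X$ lies within distance $2ky+k$ of $X_0$, so there are $O((n+y)^{2k})$ sets with a given $y$. Weyl's dimension formula gives, for $c_i\neq0$,
\[
\chi_X(1)\ge\prod_{u\le i<v}\frac{v-u+c_i}{v-u}\ge\max\left\{\binom ni,\ \binom{n-1+c_i}{c_i}\right\}.
\]
Hence, for any fixed positive integer $A$ and large $n$,
\begin{equation}\label{dim}
\chi_X(1)\ge(n+y)^A\qquad\text{whenever } y>A .
\end{equation}

Next we bound the moments. Expand the columns $(z_i^x)_i$, $x\in X\setminus X_0$, in the columns indexed by $X_0$. By Cramer's rule, $\chi_X$ is a determinant of size at most $k$. Up to sign, its entries are hook Schur functions of degree $O(n+y)$ or their complex conjugates. A hook Schur function of degree $N$ is a signed sum of at most $N$ products ${\rm h}_l\,{\rm e}_{N-l}$ of a complete and an elementary symmetric function.

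Distinct Schur functions are orthogonal on $U(n)$, and each has norm $0$ or $1$. So the integrals of $|{\rm h}_l|^{2d}$ and $|{\rm e}_l|^{2d}$ are at most the Hall product $\langle {\rm h}_l^d,{\rm h}_l^d\rangle$. This product counts $d\times d$ non-negative integer matrices with all line sums $l$, and is at most $(l+1)^{d^2}$. By the inequalities of H\"older and Minkowski,
\[
\int|\chi_X|^{2L}\le(n+y)^{C},\qquad C=C(k,L).
\]
Theorem \ref{main} and (\ref{dim}) now give $|\E\,\chi_X(w)|\le L(n+y)^{CL-\eps A}$ for $y>A$. We fix $A$ so large that $CL-\eps A\le-2k-2$. Then the sets with $y>A$ contribute $O(1)$ to (\ref{sum}).

The number of sets in $\mathcal X$ with $y\le A$ is bounded. Up to a power of the determinant, each of them gives a constituent of a tensor product of $j\le2kA^2$ copies of the standard representation or its dual. Its $2L$-th moment is thus at most $\int|\operatorname{tr}|^{2Lj}\le(Lj)!$, and its mean at $w$ is $O(1)$ by Theorem \ref{main}. This proves (\ref{sum}).
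\end{proof}

\begin{rem}
The exponents $\eps$ and $\delta$ are far from optimal, although the rate (\ref{tv}) is sharp. Our method says nothing about permutations with more than $n^{\delta}$ cycles beyond Corollary \ref{image}. In particular, Shalev's conjecture is not settled here for elements all of whose cycles are short, such as $3$-cycles.
\end{rem}

\end{document}
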